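\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pd}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\tu}{\tilde{u}}
\newcommand{\bo}{\boldsymbol{\omega}}
\DeclareMathOperator{\sech}{sech}

\begin{document}
\title[The phase shift of KP-II line solitons]
{The phase shift of KP-II line solitons under large integrable perturbations}
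\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{KP-II, line soliton, phase shift, Darboux transformation, large data}
\subjclass[2020]{Primary 35B35, 37K40; Secondary 35Q53}
\begin{abstract}
Mizumachi proved that the local phase shift of a KP-II line soliton stays
bounded under small perturbations in a weighted $H^1$ space.
We prove this for every perturbation in $L^1(\R^2)\cap L^2(\R^2)$, whatever its size.
We find the limiting profile of the phase shift uniformly in the transverse
variable, and we identify its height with half the logarithm of a transmission
coefficient of the heat operator. The bound fails if $L^1$ is replaced by $L^p$ with $p>1$.
We also prove modulational stability for all perturbations in $L^2(\R^2)$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The KP-II equation
\begin{equation}\label{eq:KP}
\pd_x(\pd_tu+\pd_x^3u+3\pd_x(u^2))+3\pd_y^2u=0\,,\qquad t>0\,,\ (x,y)\in\R^2\,,
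\end{equation}
models long waves on shallow water that depend weakly on $y$ (\cite{KP}).
Every KdV soliton gives a solution of \eqref{eq:KP}, called a line soliton.
By scaling, it is enough to consider $\varphi(x-4t)$, where $\varphi(x)=2\sech^2x$.
We study the solution with
\begin{equation}\label{eq:data}
u(0,x,y)=\varphi(x)+v_0(x,y)\,,\qquad v_0\in L^2(\R^2)\text{ real valued.}
\end{equation}
It exists for all time by the work of Molinet, Saut and Tzvetkov \cite{MST},
which builds on that of Bourgain \cite{Bourgain}.

Mizumachi \cite{Miz15,Miz18} showed that $u$ stays close to a line soliton whose amplitude
and position $x(t,y)$ depend on $t$ and $y$. His theorems require $v_0$ to be small in a space that
imposes decay in $x$ or a zero mean condition. He then obtained the following description of $x(t,y)$.

\begin{theorem}[{\cite[Theorem~1.5]{Miz19}}]\label{thm:miz}
If $\|\la x\ra(\la x\ra+\la y\ra)v_0\|_{H^1}$ is small enough, then $|x(t,y)-4t|$ is bounded by a
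constant multiple of this norm. There is a number $h$ such that, for each $\delta>0$ and as $t\to\infty$,
$x(t,y)-4t$ tends uniformly to $h$ on $|y|\le(4-\delta)t$ and to $0$ on $|y|\ge(4+\delta)t$.
\end{theorem}

More recently, Pompili \cite{Pompili} constructed the B\"acklund transform that adds a line soliton
to a small solution. Its range has codimension one in a weighted space of $L^2$ regularity, and he proved modulational
stability on that range. He conjectured that the codimension one condition reflects the large time behavior
of perturbed line solitons, and he expected stability to hold without it.
Inverse scattering near line solitons is developed in \cite{BPPP,VA,Wu}.
For large data on the zero background, decay was studied in \cite{dBM,MMPP}, and
Chen \cite{Chen} proved scattering for localized data.
We know of no earlier result on the phase shift caused by a large perturbation.

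Our first result needs neither smallness nor localization.

\begin{theorem}\label{thm:L2}
Let $u$ be the solution of \eqref{eq:KP} and \eqref{eq:data}. There is a continuous function $x(t,y)$ such that for all $t\ge0$,
\begin{equation}\label{eq:OS}
\|u(t,x,y)-\varphi(x-x(t,y))\|_{L^2(\R^2)}+\|x_y(t,\cdot)\|_{L^2(\R)}+\|x_y(t,\cdot)\|_{L^\infty(\R)}\le C\|v_0\|_{L^2}\,,
\end{equation}
where $C$ depends only on an upper bound for $\|v_0\|_{L^2}$.
\end{theorem}

Now let $v_0\in L^1\cap L^2$, and let $m$ be the bounded solution of
\begin{equation}\label{eq:m}
m_y=m_{xx}-2\tanh x\;m_x+v_0m\,,\qquad \lim_{y\to-\infty}m=1
\end{equation}
given by Lemma~\ref{lem:m}. Thus $\psi=e^ym\sech x$ solves $\psi_y=\psi_{xx}+u(0)\psi$. The transmission coefficient
\begin{equation}\label{eq:a}
a=1+\frac14\int_{\R^2}\varphi v_0m\,dxdy=\lim_{y\to\infty}\frac14\int_\R\varphi m\,dx
\end{equation}
is positive. With $\Phi(s)=(2\pi)^{-1/2}\int_{-\infty}^se^{-\tau^2/2}d\tau$, we set
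$$h=\tfrac12\log a\,,\qquad \Theta(s)=\tfrac12\log\{1+(a-1)\Phi(s)\}\,.$$
The main theorem is as follows.

\begin{theorem}\label{thm:main}
Let $v_0\in L^1(\R^2)\cap L^2(\R^2)$ and $\eps=\|v_0\|_{L^1}+\|v_0\|_{L^2}$.
The function $x(t,y)$ in Theorem~\ref{thm:L2} can be chosen so that
\begin{gather}
\label{eq:bdd}
\sup_{t\ge0,\,y\in\R}|x(t,y)-4t|\le C\eps\,,\\
\label{eq:profile}
\lim_{t\to\infty}\sup_{y\in\R}\left|x(t,y)-4t-\Theta\Big(\frac{4t+y}{2\sqrt t}\Big)-\Theta\Big(\frac{4t-y}{2\sqrt t}\Big)+h\right|=0\,,\\
\label{eq:AS}
\lim_{t\to\infty}\|u(t,x,y)-\varphi(x-x(t,y))\|_{L^2(x>\nu t)}=0\quad\text{for every $\nu>0$.}
\end{gather}
Here $C$ depends only on an upper bound for $\eps$. Moreover,
\begin{equation}\label{eq:h}
0\le h-\frac18\int_{\R^2}\varphi v_0\,dxdy\le\frac1{16}\|v_0\|_{L^2}^2\,.
\end{equation}
\end{theorem}

\begin{remark}
Since $\Theta(-\infty)=0$ and $\Theta(\infty)=h$, \eqref{eq:profile} gives both limits of Theorem~\ref{thm:miz},
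and it also covers the two fronts $y=\pm4t$. The $y$-derivative of the profile consists of the Burgers waves
of \cite[Theorem~1.4]{Miz19}. The phase shift vanishes exactly under the one scalar condition $a=1$,
as the conjecture in \cite{Pompili} suggests.
\end{remark}
\begin{remark}
The data of Theorem~\ref{thm:miz} lie in $L^1\cap L^2$. For such data, the difference between our phase and that of \cite{Miz19}
tends to zero uniformly in $y$. Indeed, both are uniformly Lipschitz in $y$, and both modulated solitons approach $u$ in $L^2$ near the crest.
We make no assertion about the asymptotics of the radiation in $x<\nu t$.
\end{remark}

The exponent $1$ in Theorem~\ref{thm:main} is optimal, and the growth found in \cite[Corollary~1.6]{Miz19} occurs whenever $a\neq1$.

\begin{corollary}\label{cor}
\textup{(i)} For any $p>1$ and any integer $s\ge0$, there are Schwartz functions $v_0$, arbitrarily small in $W^{s,p}\cap H^s$, for which $h$ is arbitrarily large.

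\textup{(ii)} For every $v_0\in L^1\cap L^2$,
$$\liminf_{t\to\infty}t^{-1}\|u(t)-\varphi(x-4t)\|_{L^2(\R^2)}^2\ge8\|\varphi(\cdot-h)-\varphi\|_{L^2(\R)}^2\,.$$
\end{corollary}

Our proof does not linearize the flow around the soliton. We take positive solutions $\psi$ and $\psi^*$ of the Lax pair and its adjoint,
and define $x(t,y)$ as the center of mass of $\psi\psi^*$. A binary Darboux transformation (\cite{MS}) removes the soliton and leaves
a solution $U$ with $\|U\|_{L^2}\le\|v_0\|_{L^2}$. A virial identity for the modified KP-II equation has a flux of favorable sign,
and it shows that $U$ leaves the half plane $x>\nu t$ however large it is. In this half plane we compare the transformed eigenfunctions
with explicit solutions of the heat equation. The resulting $L^2$ bounds on derivatives miss an $L^\infty$ bound by a logarithm.
We recover it by using one Miura transformation for each direction in frequency space.

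Several of these ideas have earlier sources. Miura transformations were applied to stability by Merle and Vega \cite{MV},
and to KP-II by Mizumachi and Tzvetkov \cite{MT}. The $L^2$ theory of the KP-II Miura transformation is due to Kenig and Martel \cite{KM}.
Pompili \cite{Pompili} analyzed it on $\R^2$ through solutions of the forced Burgers equation defined for all $y$,
and Section~\ref{sec:L2} is close in spirit to his work. The virial identity for $U$ is that of de Bouard and Martel \cite{dBM}.
Local smoothing from conservation laws with a spectral parameter appears in Killip and Vi\c{s}an \cite{KV}.
The splitting by directions recalls velocity averaging \cite{GLPS}.
Apart from standard facts on the heat equation, the only result we use without proof is the well-posedness theorem in Section~\ref{ss:lax}.

We close the introduction with some notation. Norms and integrals are over $\R^2$ unless a variable or a domain is shown,
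and $\|\cdot\|_{L^1\cap L^2}=\|\cdot\|_{L^1}+\|\cdot\|_{L^2}$. We write $\la x\ra=(1+x^2)^{1/2}$, $H^\infty=\bigcap_jH^j(\R^2)$ and
$$P_\pm(x)=\tfrac12(1\pm\tanh x)\,,\qquad \rho_0=P_+'=\varphi/4\,,\qquad p_\alpha(x)=1+\tanh\alpha x\,.$$
Let $\cC$ be the class of functions $\omega(x,y)$ such that, for every $j$, the map $y\mapsto\omega(\cdot,y)\in H^j(\R)$
is continuous and tends to $0$ as $|y|\to\infty$.
Constants in $\lesssim$ may depend on $\nu$ and on an upper bound for $\eps$. In Section~\ref{sec:L2} they depend only on an upper bound for $\|v_0\|_{L^2}$.

\section{Preliminaries}
\subsection{Heat kernels}
Let $H_s(x)=(4\pi s)^{-1/2}e^{-x^2/4s}$. For $k\in\R$, the operator $\cH_k=\pd_y-\pd_x^2-2k\pd_x$ has the fundamental solution
$G^k(x,y)=H_y(x+2ky)\mathbf 1_{y>0}$. Splitting $G^k$ into small and large $y$ and using Young's inequality, we get, uniformly in $k$,
\begin{equation}\label{eq:G1}
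\|G^k*f\|_{L^\infty}\lesssim\|f\|_{L^1}^{1/3}\|f\|_{L^2}^{2/3}\,,\qquad
\|G^k*f\|_{L^4}+\|\pd_xG^k*f\|_{L^2}\lesssim\|f\|_{L^1\cap L^2}\,.
\end{equation}
Put $G_\pm=G^{\mp1}$ and $E_\pm(x,y)=\int_x^\infty G_\pm(x',y)\,dx'$. From the explicit formulas,
\begin{gather}
\label{eq:G2}
\|\pd_x^jG_\pm(x,\cdot)\|_{L^q_y}\lesssim|x|^{\frac1{2q}-\frac{j+1}2}\quad(|x|\ge1,\ 1\le q\le\infty)\,,\qquad
G_-+E_-\lesssim e^{-x-|y|}\quad(x\ge1)\,,\\
\label{eq:G3}
\sup_{x\ne0}\big(\|G_\pm(x,\cdot)\|_{L^1_y}+\|\pd_xG_\pm(x,\cdot)\|_{L^1_y}\big)<\infty\,.
\end{gather}
For \eqref{eq:G3}, use $2\int_0^\infty e^{-s}H_s(x)\,ds=\int_0^\infty|x|s^{-1}e^{-s}H_s(x)\,ds=e^{-|x|}$.

The operator
\begin{equation}\label{eq:K}
\cK f=G_+*(P_+f)+G_-*(P_-f)+(E_+-E_-)*(\rho_0f)
\end{equation}
is the forward solution operator of $\pd_y-\pd_x^2+2\tanh x\,\pd_x$. Indeed,
\begin{equation}\label{eq:Kx}
\pd_x\cK f=\sum_\pm\{\pd_xG_\pm*(P_\pm f)\mp G_\pm*(\rho_0f)\}=\sum_\pm G_\pm*(P_\pm f_x)\,,
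\end{equation}
and $(\pd_y-\pd_x^2)\cK f=f-2\sum_\pm\pm G_\pm*(P_\pm f_x)$. Moreover $G_\pm*(P_\pm f_x)=P_\pm\pd_x\cK f$, because
$P_\pm(x')G_\pm(x-x',y)/P_\pm(x)$ is the same for both signs. Since $0\le E_+-E_-\le1$,
\begin{equation}\label{eq:Kinf}
\|\cK f\|_{L^\infty}\lesssim\|f\|_{L^1}^{1/3}\|f\|_{L^2}^{2/3}+\|\rho_0f\|_{L^1}\,.
\end{equation}

\begin{lemma}\label{lem:m}
Let $\cT$ be $\cK$ or the convolution with $G^k$, and let $\|v\|_{L^1\cap L^2}\le\eps$.
Then $I-\cT v$ is invertible on $L^\infty$ and $\|(I-\cT v)^{-1}\|\lesssim1$. The solution of $m=1+\cT(vm)$ is positive, and
$\|\log m\|_{L^\infty}\lesssim\eps$. The constants do not depend on $k$.
\end{lemma}
\begin{proof}
We use Khas'minskii's argument. By \eqref{eq:G1} and \eqref{eq:Kinf}, the $y$-axis can be divided into $O(1+\eps^2)$ intervals $I_j$
such that $\|\cT v\mathbf 1_{I_j}\|\le1/4$. Since $\cT$ is of Volterra type in $y$, we can solve on one interval after another.
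This bounds the inverse and gives $|m-1|\lesssim\eps$.
The solution on $I_j$ with initial value $1$ is at least $2/3$. So for smooth $v$, the comparison principle shows that
$\inf_xm$ loses at most a factor $2/3$ across each interval. General $v$ follows by density.
\end{proof}

For $\cT=\cK$ and $v=v_0$, this defines the solution of \eqref{eq:m}. Let $A(y)=\int\rho_0m\,dx$. Since $\rho_0'=-2\rho_0\tanh x$,
\begin{equation}\label{eq:A}
A'=\int\rho_0v_0m\,dx\,,\quad A(-\infty)=1\,,\quad A(\infty)=a\,,\quad\|A'\|_{L^1}+\|\log A\|_{L^\infty}\lesssim\eps\,.
\end{equation}

\subsection{Regular solutions and the Lax pair}\label{ss:lax}
Let the background $u^0$ be $0$ or $\varphi(x-4t)$, and write $v=u-u^0$. By \cite{Bourgain} and \cite{MST},
for $s\ge0$ and $v(0)\in H^s(\R^2)$, equation \eqref{eq:KP} has a global solution with $v\in C(\R;H^s)$. It is unique in a Bourgain space,
and $v(0)\mapsto v$ is continuous from $L^2$ to $C([0,T];L^2)$ for every $T$.

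We call $u$ \emph{regular} if $v(0)\in\cD:=\pd_xC_0^\infty(\R^2)$. Any $f\in L^2$ is an $L^2$ limit of functions $f_j\in\cD$:
approximate $f$ in $C_0^\infty$, and cancel the integral in $x$ by a very wide bump placed far to the left.
If $f\in L^1(x>0)$, this also gives convergence in $L^1(x>0)$. If $f\in L^1$, it gives
\begin{equation}\label{eq:approx}
\|f_j\|_{L^1}\le3\|f\|_{L^1}\,,\qquad f_j\to f\ \text{ in $L^1(x>-R)$ for every $R$.}
\end{equation}

For a regular solution, Duhamel's formula gives $W:=\pd_x^{-1}v_y\in C(\R;H^\infty)$, and
\begin{equation}\label{eq:sys}
u_t+u_{xxx}+6uu_x+3W_y=0\,,\qquad W_x=u_y\,.
\end{equation}
Also, $\la y\ra v$ is bounded in $H^\infty$ locally in $t$. This follows from the usual energy estimates with bounded weights $\zeta(y)$ approximating $\la y\ra$.
The only new terms are $12\int\zeta\zeta'\,\pd^\beta v\,\pd^\beta W$. In particular $v(t)\in L^1_yH^j_x$ for every $j$.

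The Lax pair of $(u,W)$ is
\begin{equation}\label{eq:lax}
\psi_y=\psi_{xx}+u\psi\,,\qquad\psi_t=-4\psi_{xxx}-6u\psi_x-3u_x\psi-3W\psi\,.
\end{equation}
The adjoint pair is obtained by replacing $\pd_y$ by $-\pd_y$ and $W$ by $-W$. For $\theta=\log\psi$, \eqref{eq:lax} reads
\begin{equation}\label{eq:loglax}
\theta_y=\theta_{xx}+\theta_x^2+u\,,\qquad
Z:=\theta_t+\theta_{xxx}-2\theta_x^3+6\theta_x\theta_y+3\theta_{xy}+3W=0\,.
\end{equation}
If only the first equation and $W_x=u_y$ are assumed, differentiation gives
\begin{equation}\label{eq:compat}
(\pd_y-\pd_x^2-2\theta_x\pd_x)Z=u_t+u_{xxx}+6uu_x+3W_y\,.
\end{equation}

\begin{lemma}\label{lem:lax}
Let $u$ be regular. If $u^0=0$, let $\psi^0=e^{kx+k^2y-4k^3t}$ and $\cT=G^k*$.
If $u^0=\varphi(x-4t)$, let $\psi^0=e^y\sech(x-4t)$, and let $\cT$ be $\cK$ in the variable $x-4t$.
Let $m(t)=1+\cT(v(t)m(t))$. Then $\psi=\psi^0m$ solves \eqref{eq:lax}, all $(x,y)$-derivatives of $m$ are bounded, and $m_x(t)\in\cC$.
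The bounds are locally uniform in $t$.
\end{lemma}
\begin{proof}
The derivatives are bounded by parabolic regularity. We have $m_x\in\cC$ by \eqref{eq:Kx}, or its analogue for $G^k$, and dominated convergence.
Here we use that $\pd_x(vm)\in L^1_yH^j_x$ and that the heat semigroup tends strongly to $0$ on $H^j(\R)$.

Let $m^{y_0}$ be the solution in $y\ge y_0$ that equals $1$ at $y=y_0$. It is $C^1$ in $t$. As $y_0\to-\infty$, it converges to $m$ with its $(x,y)$-derivatives.
For $\theta=\log(\psi^0m^{y_0})$, the function $Z$ is bounded on bounded $y$-intervals, and it equals $6v\psi^0_x/\psi^0+3v_x+3W$ at $y=y_0$.
These values tend to $0$ uniformly as $y_0\to-\infty$. By \eqref{eq:compat} and the maximum principle, $Z\to0$ uniformly.
\end{proof}

\subsection{Identities for the Miura transformation}
We shall use the one-dimensional inequalities
\begin{gather}
\label{eq:GN1}
\|\omega\|_{L^6_x}^6\lesssim\|\omega\|_{L^2_x}^4\|\omega_x\|_{L^2_x}^2\,,\\
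\label{eq:GN2}
\int\sigma|f|\omega^2dx\lesssim\|f\|_{L^2_x}\Big(\int\sigma\omega^2dx\Big)^{3/4}\Big(\int\sigma(\omega_x^2+\alpha^2\omega^2)dx\Big)^{1/4}
\quad\text{if $|\sigma'|\le2\alpha\sigma$.}
\end{gather}
The first also holds on half lines. The second is the $L^4$ Gagliardo--Nirenberg inequality for $\sqrt\sigma\,\omega$.

\begin{lemma}\label{lem:burgers}
Let $b$ be a constant or $b=-\tanh x$, and let $f\in H^\infty$. Suppose that $\omega\in\cC$ solves
$\pm\omega_y=\omega_{xx}+(2b\omega+\omega^2+f)_x$ for one choice of sign. Then $\omega_x,\omega_y\in H^\infty$ and
\begin{gather}
\label{eq:E1}
\|f+2\omega_x\|_{L^2}^2+4\int|b'|\omega^2=\|f\|_{L^2}^2\,,\\
\label{eq:E2}
\|\omega\|_{L^\infty_yL^2_x}+\|\omega_x\|_{L^2}+\|\omega\|_{L^6}\le C\|f\|_{L^2}\quad\text{with an absolute constant $C$.}
\end{gather}
\end{lemma}
\begin{proof}
We have $\pm\frac12\frac d{dy}\int\omega^2dx=-\int(\omega_x^2+f\omega_x+|b'|\omega^2)\,dx$.
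Integration in $y$ gives \eqref{eq:E1} and, with \eqref{eq:GN1}, \eqref{eq:E2}.
For $j\ge1$, the differentiated equation gives $\|\pd_x^{j+1}\omega\|_{L^2}\lesssim\|\pd_x^j(2b\omega+\omega^2+f)\|_{L^2}$, which is finite by induction.
The equation then controls the $y$-derivatives.
\end{proof}

The next identity is verified in Appendix~\ref{ap}.

\begin{lemma}\label{lem:identity}
Let $\psi>0$ solve the Lax pair of $(U,V)$, where $V_x=U_y$, and let $\psi^0>0$ solve $\psi^0_y=\psi^0_{xx}$. Put
$$r=\frac{\psi^0_x}{\psi^0}\,,\quad\omega=\pd_x\log\frac{\psi}{\psi^0}\,,\quad q=U+\omega_x+2r\omega\,,\quad
\cR=\pd_x\frac{\psi^0_t+4\psi^0_{xxx}}{\psi^0}\,.$$
Then
\begin{multline}\label{eq:virial}
\pd_t\omega^2+\pd_x\{(\omega^2)_{xx}-3\omega_x^2-3q^2+12r_x\omega^2-8r\omega^3\}+\pd_y\{6q\omega+4\omega^3\}\\
=12r_{xx}\omega^2-8r_x\omega^3-12r_xU\omega-2\cR\omega\,.
\end{multline}
\end{lemma}

We will integrate \eqref{eq:virial} against bounded weights that do not depend on $y$, with $\omega(t)$ in the class $\cC$ on the support of the weight.
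We integrate first over $|y|<Y$. The boundary terms tend to $0$ in $L^1_t$ as $Y\to\infty$, so we omit them from now on.

\section{Removal of the line soliton}\label{sec:removal}
Let $u$ be a regular solution of \eqref{eq:KP} and \eqref{eq:data}. In this section $P_\pm$ and $\rho_0$ are evaluated at $x-4t$.
Let $\psi=e^y\sech(x-4t)\,m$ be given by Lemma~\ref{lem:lax}. A star denotes the same construction carried out for $u(t,x,-y)$ and then reflected back.
Thus $\psi^*=e^{-y}\sech(x-4t)\,m^*$ solves the adjoint pair, and $m^*\to1$ as $y\to\infty$.

The two pairs show that $\pd_y(\psi\psi^*)$ and $\pd_t(\psi\psi^*)$ are $x$-derivatives of exponentially decaying functions.
Hence $\int\psi\psi^*dx$ is constant. Letting $y\to\infty$ at $t=0$, we find that it equals $2a$. By symmetry $a^*=a$. We define
\begin{equation}\label{eq:phase}
\varkappa=\frac{mm^*}a\,,\quad\rho=\frac{\psi\psi^*}{2a}=\rho_0\varkappa\,,\quad P=\int_{-\infty}^x\rho\,dx'\,,\quad x(t,y)=\int x\rho\,dx\,.
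\end{equation}
With $w=\psi_x/\psi$ and $w^*=\psi^*_x/\psi^*$, the two pairs give
\begin{equation}\label{eq:P}
\begin{gathered}
\rho_x=(w+w^*)\rho\,,\qquad P_y=(w-w^*)\rho\,,\\
P_t=-\{4(w^2-ww^*+w^{*2}+w_x+w^*_x)+6u\}\rho\,.
\end{gathered}
\end{equation}
Let
$$\tu=u+2w_x\,,\quad\chi_+=\frac P\psi\,,\quad\chi_-=\frac{1-P}\psi\,,\quad
U=u+2\pd_x^2\log P\,,\quad V=W+2\pd_x\pd_y\log P\,,$$
and define $\omega_\pm$ by $\pd_x\log\chi_\pm=\pm1+\omega_\pm$.

\begin{lemma}\label{lem:darboux}
The pair $(U,V)$ solves \eqref{eq:sys} and is bounded in $H^\infty$ locally in $t$.
The function $\psi/P$ solves its Lax pair, and $\psi^*/P$ solves its adjoint pair. Moreover $\omega_\pm(t)\in\cC$,
\begin{gather}
\label{eq:ompm}
-\pd_y\omega_\pm=\pd_x^2\omega_\pm+\pd_x(\pm2\omega_\pm+\omega_\pm^2+\tu)\,,\\
\label{eq:apriori}
\|U(t)\|_{L^2}=\|\tu(t)\|_{L^2}\le\|v_0\|_{L^2}\,,\qquad
\|\omega_\pm\|_{L^\infty_yL^2_x}+\|\pd_x\omega_\pm\|_{L^2}+\|\omega_\pm\|_{L^6}\le C\|v_0\|_{L^2}\,.
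\end{gather}
\end{lemma}
\begin{proof}
Substituting $-\theta$ in the adjoint form of \eqref{eq:loglax} shows that $1/\psi$ solves the adjoint pair of $(\tu,W+2w_y)$.
The function $P/\psi$ solves the same pair if
$$P_y=2wP_x-P_{xx}\,,\qquad P_t=-4P_{xxx}+12wP_{xx}-(12w^2+6u)P_x\,,$$
and these equations follow from \eqref{eq:P}. So $\chi_\pm$ solve that pair, which gives \eqref{eq:ompm}.
The same substitution, applied to $\chi_+$, shows that $1/\chi_+=\psi/P$ solves the Lax pair of $(U,V)$. Then \eqref{eq:sys} follows from \eqref{eq:compat}.
The claim on $\psi^*/P$ follows by symmetry.

Let $\mu=\log m$. Then $\tu=v+2\mu_{xx}$, and Lemma~\ref{lem:burgers} applies to $\mu_x$ with $b=-\tanh(x-4t)$ and $f=v$.
Thus $\tu,w_y\in H^\infty$, and at $t=0$,
\begin{equation}\label{eq:mu}
\|\tu(0)\|_{L^2}^2+2\int\varphi\mu_x^2=\|v_0\|_{L^2}^2\,,\qquad\|\mu_x\|_{L^\infty_yL^2_x}\le C\|v_0\|_{L^2}\,.
\end{equation}
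The functions $Q_+=P/P_+$ and $Q_-=(1-P)/P_-$ are averages of $\varkappa$, and $\omega_\pm=\pd_x\log(Q_\pm/m)$. Integration by parts gives
\begin{equation}\label{eq:Q}
\pd_xQ_+=2\int_{-\infty}^xe^{-2(x-x')}P_-\varkappa_x\,dx'\,,\qquad
\pd_xQ_-=2\int_x^\infty e^{2(x-x')}P_+\varkappa_x\,dx'\,.
\end{equation}
Hence $\omega_\pm\in\cC$. Apply Lemma~\ref{lem:burgers} to \eqref{eq:ompm}. We find that
$U=\tu+2\pd_x\omega_+$ and $V=W+2w_y+2\pd_y\omega_+$ lie in $H^\infty$, and that $\|U\|_{L^2}=\|\tu\|_{L^2}$.
Since \eqref{eq:sys} conserves $\|U\|_{L^2}$, \eqref{eq:apriori} follows from \eqref{eq:mu} and \eqref{eq:E2}.
\end{proof}

Next we express $u$ in terms of the transformed objects. Write
$$\frac\psi P=2e^{-(x-4t)+y}M\,,\qquad\frac{\psi^*}P=2e^{-(x-4t)-y}M^*\,,\qquad\Gamma=\log\frac{MM^*}a\,.$$
Thus $M=m/Q_+$ and $\pd_x\log M=-\omega_+$. Define $F$ and $\Lambda$ by
$$F=\log\frac P{1-P}=2(x-4t)-\Lambda\,.$$
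Then $P=P_+(F/2)$, where $P_+$ now has its original argument, and $\Lambda_x=\omega_--\omega_+$. Since $\pd_x(1/P)=-2e^{-2(x-4t)+\Gamma}$,
\begin{equation}\label{eq:Lambda}
e^{\Lambda(t,x,y)}=\int_0^\infty2e^{-2s}e^{\Gamma(t,x+s,y)}\,ds\,.
\end{equation}
Finally, $u-U=2\pd_x^2\log(1+e^{-F})$ and \eqref{eq:phase} give
\begin{gather}
\label{eq:recon}
u=U+2(1-P)\Lambda_{xx}+(1-\Lambda_x/2)^2\varphi(F/2)\,,\\
\label{eq:mean}
x(t,y)-\beta=\int\{P_+(x-\beta)-P_+(F/2)\}\,dx\qquad\text{for every $\beta\in\R$.}
\end{gather}

\section{The $L^2(\R^2)$ estimate}\label{sec:L2}
In this section we prove Theorem~\ref{thm:L2}. For a regular solution, let $z=x-x(t,y)$, $\varpi=P(1-P)$, $\bo=(\omega_+,\omega_-)$ and
$$d(t,y)=\|\Lambda_x\|_{L^2_x(|z|<1)}+\|e^{-|z|/8}\Lambda_{xx}\|_{L^2_x}\,.$$

\begin{lemma}\label{lem:slice}
We have $\varpi\gtrsim1$ for $|z|\le1$, and for every $(t,y)$,
\begin{equation}\label{eq:slice}
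\|u-U-2(1-P)\Lambda_{xx}-\varphi(z)\|_{L^2_x}\lesssim d(t,y)\,.
\end{equation}
\end{lemma}
\begin{proof}
Let $\gamma$ be the zero of the increasing function $F(t,\cdot,y)$. By \eqref{eq:apriori},
$$F-2(x-\gamma)=-\int_\gamma^x\Lambda_x\,dx'=O(|x-\gamma|^{1/2})\,.$$
So \eqref{eq:mean} with $\beta=\gamma$ gives $|x(t,y)-\gamma|\lesssim1$. Hence $|F-2z|\lesssim\la z\ra^{1/2}$, which proves the first claim.
By the definition of $d$, we have $|\Lambda_x|\lesssim e^{|z|/4}d$, and so $|F-2(x-\gamma)|\lesssim e^{|z|/4}d$.
Using \eqref{eq:mean} again, we get $|x(t,y)-\gamma|\lesssim d$ and $|F-2z|\lesssim e^{|z|/4}d$. Therefore
$$|(1-\Lambda_x/2)^2\varphi(F/2)-\varphi(z)|\lesssim e^{-|z|}e^{|z|/4}(1+|\Lambda_x|)\,d\,,$$
and \eqref{eq:slice} follows from \eqref{eq:recon} and \eqref{eq:apriori}.
\end{proof}

\begin{lemma}\label{lem:crest}
For every $t$, we have $\int\varpi|\bo|^2\lesssim\|v_0\|_{L^2}^2$.
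\end{lemma}
\begin{proof}
Since $F=\log(\chi_+/\chi_-)$, we have $F_x=2+\omega_+-\omega_-$ and $-F_y=F_{xx}+(\omega_++\omega_-)F_x$. For $\omega=\omega_\pm$, \eqref{eq:ompm} gives
$$-\frac d{dy}\int P\omega^2dx=\int\Big\{-\varpi F_y\omega^2-2(P\omega)_x(\omega_x+\tu)\mp2\varpi F_x\omega^2-\frac43\varpi F_x\omega^3\Big\}dx\,.$$
The third term is $\mp4\varpi\omega^2$ up to cubic terms. Integrate over $|y|<Y$ and use \eqref{eq:apriori}. With all integrals over $|y|<Y$, we get
$$\int\varpi|\bo|^2\lesssim\|v_0\|_{L^2}^2+\int\varpi\big\{|\bo|^3+|\bo|^4+(|\bo|+|\bo|^2)(|\bo_x|+|\tu|)\big\}\,.$$
For any $\delta>0$, the expression in braces is at most $\delta|\bo|^2+C_\delta(|\bo|^6+|\bo_x|^2+\tu^2)$.
Take $\delta$ small, use \eqref{eq:apriori}, and let $Y\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:L2}]
First let $u$ be regular. The two lemmas and \eqref{eq:apriori} give $\|d\|_{L^2_y}\lesssim\|v_0\|_{L^2}$, and hence the bound on $u-\varphi(z)$.
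Since $1/\psi=\chi_++\chi_-$,
$$-w=2P-1+P\omega_++(1-P)\omega_-\,.$$
Thus $w$, and likewise $w^*$, is the sum of a function bounded by $1$ and a function bounded in $L^\infty_yL^2_x$. By \eqref{eq:P},
$\|\rho\|_{L^\infty_x}\le\int|w+w^*|\rho\,dx\lesssim1+\|\rho\|_{L^\infty_x}^{1/2}$, so $\rho\lesssim1$.
From \eqref{eq:P}, \eqref{eq:mean} and $\int(w+w^*)\rho\,dx=\int(2P-1)\rho\,dx=0$, we get
$$x_y=2\int\{P\omega_++(1-P)\omega_-\}\rho\,dx\,,\qquad x_t=\int(6u-12ww^*)\rho\,dx\,.$$
Hence $\|x_y\|_{L^\infty}\lesssim\|v_0\|_{L^2}$. Since $\rho=\varpi F_x$, we also have
$\|x_y\|_{L^2}^2\lesssim\int\varpi(|\bo|^2+|\bo|^3)\lesssim\|v_0\|_{L^2}^2$. This proves \eqref{eq:OS}.
Moreover $|x_t|\lesssim1+\|u(t,\cdot,y)\|_{L^2_x}$, so $x_t$ is bounded in $L^\infty_tL^2_{y,\mathrm{loc}}$.
Finally, $x(0,\cdot)$ is bounded, because it is Lipschitz and $\|\varphi(x-x(0,y))-\varphi\|_{L^2}\lesssim1$.

For general $v_0$, take data in $\cD$ that converge to $v_0$ in $L^2$. By the bounds just proved, the corresponding phases are locally bounded and equicontinuous.
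A subsequence converges locally uniformly. Its limit satisfies \eqref{eq:OS} by continuity of the flow and lower semicontinuity of the norms.
\end{proof}

\section{Estimates of the initial data}\label{sec:init}
From here until the proof of Theorem~\ref{thm:main}, $u$ is regular and $\eps=\|v_0\|_{L^1\cap L^2}$.
We take $\nu\in(0,1]$, $L\ge L_0$ and $0\le t\le L$, where $L_0$ is large and depends only on $\nu$ and on an upper bound for $\eps$. Let
$$\Omega_\nu=\{(x,y)\mid x>\nu L\}\,,\qquad\eps_L=\|v_0\|_{L^1\cap L^2(x>\sqrt L)}+\eps L^{-1/8}\,.$$
Since $\nu$ is arbitrary, an estimate proved on $\Omega_\nu$ may be used later on $\Omega_{\nu/2}$.

We will compare $M$ with
\begin{equation}\label{eq:N}
N(t,x,y)=N_0(x+12t,y+12t)\,,\qquad N_0(x,y)=1+\int E_+(x,y-y')A'(y')\,dy'\quad(x>0)\,.
\end{equation}
Let $f=\log M$, $f^0=\log N$ and $g=f-f^0$.

For $x,y>0$ we have $E_+(x,y)=\Phi\big((2y-x)/\sqrt{2y}\big)$, which increases from $0$ to $1$ in $y$.
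So $N_0$ is an average of values of $A$. Since $\pd_xE_+=-G_+$, \eqref{eq:G2} and \eqref{eq:A} give
\begin{equation}\label{eq:f0}
|f^0|\lesssim\eps\,,\qquad\|\pd_x^jf^0(t,x,\cdot)\|_{L^q_y}\lesssim\eps x^{\frac1{2q}-\frac j2}\qquad(x\ge1,\ j\ge1,\ 1\le q\le\infty)\,.
\end{equation}
We also have $\|\pd_x^jG_+(\cdot,y)\|_{L^2(x>1)}\lesssim\la y\ra^{-1/4}$. So on $x>1$, the function $f^0_x$ is in the class $\cC$ and is $O(\eps)$ in $L^\infty_yL^2_x$.

Since $\cH_{-1}N=0$, the function $\psi^0=2e^{-(x-4t)+y}N$ solves $\psi^0_y=\psi^0_{xx}$ in $x>0$. Moreover $N_t=12(N_{xx}-N_x)$.
Thus, in Lemma~\ref{lem:identity} with $\psi/P$ in place of $\psi$, we have $\omega=g_x$, $r=-1+f^0_x$ and $\cR=4\pd_x(N_{xxx}/N)$.
By \eqref{eq:f0} and \eqref{eq:apriori}, on $\Omega_\nu$,
\begin{gather}
\label{eq:r}
|r|\lesssim1\,,\qquad|r_x|+|r_{xx}|\lesssim L^{-1}\,,\qquad\|\cR\|_{L^2}\lesssim\eps L^{-5/4}\,,\\
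\label{eq:gapriori}
\|g_x\|_{L^\infty_yL^2_x}+\|g_{xx}\|_{L^2}+\|g_x\|_{L^6}\lesssim\eps\,.
\end{gather}

\begin{lemma}\label{lem:init}
At $t=0$,
\begin{gather}
\label{eq:U0}
\|U\|_{L^1(x>0)}\lesssim\eps\,,\qquad\|U\|_{L^1\cap L^2(\Omega_\nu)}\lesssim\eps_L\,,\\
\label{eq:g0}
\|g\|_{L^\infty(\Omega_\nu)}+\|g_x\|_{L^2(\Omega_\nu)}\lesssim\eps_L\,.
\end{gather}
\end{lemma}
\begin{proof}
Let $S=v_0m$ and $Q=Q_+$. By \eqref{eq:Kx} and \eqref{eq:G3}, $\sup_x\|m_x(x,\cdot)\|_{L^1_y}\lesssim\eps$.
The same holds for $m^*$, hence for $\varkappa$. By \eqref{eq:mu}, $\varkappa_x$ is $O(\eps)$ in $L^\infty_yL^2_x$ and $\sqrt\varphi\,\varkappa_x$ is $O(\eps)$ in $L^2$.
Now \eqref{eq:Q} reads $Q_x=2e^{-2x}\int_{-\infty}^xP_+\varkappa_x\,dx'$. Also $Q_{xx}=2P_-\varkappa_x-2Q_x$, and $Q\to1$ as $x\to\infty$. Hence for $R\ge0$,
\begin{equation}\label{eq:Qest}
\|Q-1\|_{L^\infty(x>R)}+\|Q_x\|_{L^1\cap L^\infty(x>R)}+\|Q_{xx}\|_{L^1\cap L^2(x>R)}\lesssim\eps e^{-R}\,.
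\end{equation}
Since $U=v_0+2\pd_x^2\log Q$ and $|\log Q|\lesssim\eps$, this proves \eqref{eq:U0}.

Write $\rho_0S=\delta(x)A'(y)+\pd_xS_0$, where $S_0=\int_{-\infty}^x\rho_0S\,dx'$ for $x<0$ and $S_0=-\int_x^\infty\rho_0S\,dx'$ for $x>0$.
Then $\|e^{|x|/2}S_0\|_{L^1\cap L^2}\lesssim\eps$. By \eqref{eq:K},
$$m-N_0=G_+*(P_+S-S_0)+G_-*(P_-S+S_0)-\int E_-(x,y-y')A'(y')\,dy'\,.$$
By \eqref{eq:G2}, the last term and its $x$-derivative are $O(\eps e^{-\nu L})$ in every $L^q(\Omega_\nu)$.
Split the sources of the other two terms at $x=\nu L/2$. The right parts are $O(\eps_L)$ in $L^1\cap L^2$, and we apply \eqref{eq:G1}.
The left parts are $O(\eps)$ in $L^1$, and \eqref{eq:G2} gives
$$\|G_\pm\|_{L^4\cap L^\infty(x>\nu L/2)}+\|\pd_xG_\pm\|_{L^2(x>\nu L/2)}\lesssim L^{-1/8}\,.$$
Thus $\|m-N_0\|_{L^4\cap L^\infty(\Omega_\nu)}+\|\pd_x(m-N_0)\|_{L^2(\Omega_\nu)}\lesssim\eps_L$. Finally,
$$g=\log\frac m{N_0}-\log Q\,,\qquad g_x=\frac{\pd_x(m-N_0)-(m-N_0)f^0_x}m-\frac{Q_x}Q\,,$$
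and $\|f^0_x\|_{L^4(\Omega_\nu)}\lesssim\eps$ by \eqref{eq:f0}. Together with \eqref{eq:Qest}, this gives \eqref{eq:g0}.
\end{proof}

\section{Decay estimates for the solitonless part}
A \emph{cutoff at scale $L$} is a smooth function $\zeta$, supported in a square $\cQ\subset\Omega_\nu$ of side $\nu L$, with $|\pd^\beta\zeta|\lesssim L^{-|\beta|}$.
Let $(\xi,\eta)$ be the Fourier variables. For $1\le\ell\le L$ and $0<\theta\le1$, put
$$\Sigma_\ell=\Big\{\frac1{2\ell}\le|(\xi,\eta)|\le\frac1\ell\Big\}\,,\qquad
\Sigma_{\ell,\theta}=\Sigma_\ell\cap\Big\{\theta\le\Big|\frac\eta{2\xi}\Big|\le\frac1\theta\Big\}\,,\qquad
\delta_\ell=\max\Big(\frac1\ell,\frac\ell L\Big)\,.$$
The aim of this section is the following.

\begin{proposition}\label{prop:U}
For $0\le t\le L$ and every cutoff $\zeta$ at scale $L$,
\begin{gather}
\label{eq:Udecay}
\|U(t)\|_{L^2(\Omega_\nu)}\lesssim\eps_L\,,\\
\label{eq:Ulow}
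\big\|\widehat{\zeta U(t)}\big\|_{L^2(\Sigma_{\ell,\theta})}\lesssim\eps\,\theta^{-5}\delta_\ell^{1/2}\,.
\end{gather}
\end{proposition}

We need two lemmas. The first will also be applied to $g_x$.

\begin{lemma}\label{lem:transport}
In the setting of Lemma~\ref{lem:identity}, suppose that on $[0,L]\times\Omega_{\nu/2}$ we have $|r|\le\bar r$ with $\bar r\ge1$, and $|r_x|+|r_{xx}|\lesssim1/L$.
Suppose also that $\omega(t)$ is in the class $\cC$ there, boundedly in $t$. Then
$$\|\omega(t)\|_{L^2(\Omega_\nu)}^2\lesssim\|\omega(0)\|_{L^2}^2+\sup_{[0,L]}
\big\{\bar r^4\|\omega\|_{L^6}^6+\|U\|_{L^2}^2+L^{-2}\|\omega_x\|_{L^2}^2+L^2\|\cR\|_{L^2}^2\big\}\,,$$
where the norms on the right are taken over $\Omega_{\nu/2}$. The constant does not depend on $\bar r$.
\end{lemma}
\begin{proof}
Choose a nondecreasing $\phi_0$, equal to $0$ on $(-\infty,\nu/2]$ and to $1$ on $[3\nu/4,\infty)$, with $\sqrt{\phi_0'}$ smooth.
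Let $\phi=\phi_0((x-\nu t/4)/L)$. Then $0\le\phi_x\lesssim1/L$ and $|\phi_{xx}|\lesssim L^{-3/2}\sqrt{\phi_x}$. By \eqref{eq:virial},
\begin{multline*}
\frac d{dt}\int\phi\omega^2+\frac\nu4\int\phi_x\omega^2\le\int\phi_x(12|r_x|\omega^2+8\bar r|\omega|^3)+2\int|\phi_{xx}\omega\omega_x|\\
+\frac CL\int\phi(\omega^2+|\omega|^3+|U\omega|)+2\int\phi|\cR\omega|\,.
\end{multline*}
We have $12|r_x|\le\nu/16$ for $L\ge L_0$. By Young's inequality,
$$8\bar r|\omega|^3\le\frac\nu{16}\omega^2+C\bar r^4\omega^6\,,\qquad
2|\phi_{xx}\omega\omega_x|\le\frac\nu{16}\phi_x\omega^2+CL^{-3}\omega_x^2\,,\qquad|\omega|^3\le\omega^2+\omega^6\,.$$
So $\frac d{dt}\int\phi\omega^2$ is at most $C/L$ times the sum of $\int\phi\omega^2$ and the expression in braces. Gronwall's inequality on $[0,L]$ finishes the proof.
\end{proof}

We may assume, in the rest of this section, that $U$ is a regular solution on the zero background.
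Indeed, approximate $U(0)$ in $L^2$ and in $L^1(x>0)$ by data in $\cD$, and let $U_j$ be the corresponding solutions. By \eqref{eq:sys},
$$\frac d{dt}\|U-U_j\|_{L^2}^2=-6\int U_x(U-U_j)^2\,,$$
so $U_j\to U$ in $C([0,L];L^2)$. The only properties of $U(0)$ that we use are $\|U(0)\|_{L^2}\lesssim\eps$ and \eqref{eq:U0}, and these pass to $U_j(0)$ for large $j$.

For $k>0$, let $e^{kx+k^2y-4k^3t}m_k$ be the solution of the Lax pair of $U$ given by Lemma~\ref{lem:lax}, and let $\omega_k=\pd_x\log m_k$. Then
\begin{equation}\label{eq:omk}
\cH_k\omega_k=\pd_x(U+\omega_k^2)\,,\qquad
\|\omega_k\|_{L^\infty_yL^2_x}+\|\pd_x\omega_k\|_{L^2}+\|\omega_k\|_{L^6}\lesssim\eps\,,
\end{equation}
by Lemma~\ref{lem:burgers}, and \eqref{eq:virial} holds with $r=k$ and $\cR=0$.
For $k>0$, this equation transports to the left as $y$ increases. This is why integrability of $U(0)$ on a half plane is enough.

\begin{lemma}\label{lem:omk}
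There is $\alpha_0>0$ such that for $k>0$, $0<\alpha\le\alpha_0\min(k,1)^3$ and $R\ge1$,
$$\int p_\alpha(x-2R)\,\omega_k(0)^2\lesssim\|U(0)\|_{L^1\cap L^2(x>R)}^2+(k\alpha)^{-1}e^{-2\alpha R}\eps^2\,.$$
The constant does not depend on $k$, $\alpha$ or $R$.
\end{lemma}
\begin{proof}
Use a smooth partition of unity to write $U(0)=U'+U''$, with $U'$ supported in $x\ge R$ and $U''$ in $x\le R+1$.
Let $m'=1+G^k*(U'm')$ and $\omega'=\pd_x\log m'$; in this proof, primes on $U$, $m$ and $\omega$ are labels. By Lemma~\ref{lem:m} and \eqref{eq:G1},
$\|\omega'\|_{L^2}\lesssim\|U'\|_{L^1\cap L^2}$. With Lemma~\ref{lem:burgers}, this gives $\int\|\omega'\|_{L^\infty_x}^2dy\lesssim1$.

The difference $\omega=\omega_k(0)-\omega'$ solves $\cH_k\omega=\pd_x\{(2\omega'+\omega)\omega+U''\}$. It vanishes for $y\ll0$ and decays rapidly in $x$.
Let $\sigma=p_\alpha(x-2R)$ and $\phi=\int_{-\infty}^x\sigma=\alpha^{-1}\log(1+e^{2\alpha(x-2R)})$. Then $0\le\sigma_x\le2\alpha\sigma$ and $\sigma\le2\alpha\phi$. We have
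\begin{multline*}
\frac12\frac d{dy}\int\phi\omega^2dx+\int(\phi\omega_x^2+k\sigma\omega^2)\,dx\\
=\int\Big\{\frac12\sigma_x\omega^2-\sigma\Big(\frac23\omega+2\omega'\Big)\omega^2-2\phi\omega'\omega\omega_x-(\sigma\omega+\phi\omega_x)U''\Big\}dx\,.
\end{multline*}
By \eqref{eq:GN2} and the $L^\infty_yL^2_x$ bounds for $\omega$ and $\omega'$, the second term on the right is at most
$$\frac k8\int\sigma\omega^2dx+Ck^{-3}\int(\alpha\phi\omega_x^2+\alpha^2\sigma\omega^2)\,dx\,.$$
For small $\alpha_0$, the whole right side is therefore at most
$$\frac12\int(\phi\omega_x^2+k\sigma\omega^2)\,dx+C\|\omega'\|_{L^\infty_x}^2\int\phi\omega^2dx+C\int\phi(U'')^2dx\,.$$
Gronwall's inequality gives $k\int\sigma\omega^2\lesssim\int\phi(U'')^2\lesssim\alpha^{-1}e^{-2\alpha R}\eps^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:U}]
We begin with \eqref{eq:Udecay}. Let $\phi=p_\alpha(x-\nu t/2-\nu L/2)$ and $\sigma=\phi_x$, so that $|\sigma_x|\le2\alpha\sigma$ and $|\sigma_{xx}|\le4\alpha^2\sigma$.
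For $\omega=\omega_k$, \eqref{eq:virial} gives
$$\frac d{dt}\int\phi\omega^2+\int\sigma\Big(\frac\nu2\omega^2+3\omega_x^2+3q^2\Big)=\int\sigma_{xx}\omega^2-8k\int\sigma\omega^3\,.$$
By \eqref{eq:GN2} and \eqref{eq:omk}, $\int\sigma|\omega|^3\lesssim\int\sigma(\omega^2+\omega_x^2)$.
Fix $k$ small, and then $\alpha$ small as in Lemma~\ref{lem:omk}, so that the right side is at most half of the second term on the left.
Since $U=q-\omega_x-2k\omega$, there is $c_1>0$ with
\begin{equation}\label{eq:mono}
\frac d{dt}\int\phi\omega^2+c_1\int\sigma U^2\le0\,.
\end{equation}
On the other hand, \eqref{eq:sys} gives
$$\frac d{dt}\int\phi U^2+\int\sigma\Big(\frac\nu2U^2+3U_x^2+3V^2\Big)=\int\sigma_{xx}U^2+4\int\sigma U^3\,.$$
Let $D=\int\sigma(U^2+U_x^2+V^2)$. Since $\frac d{dy}\int\sigma U^2dx=-2\int(\sigma U)_xV\,dx$, we have $\sup_y\int\sigma U^2dx\lesssim D$.
The Gagliardo--Nirenberg inequality in $x$ then gives
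$$\int\sigma|U|^3\le\|U\|_{L^2}\|\sqrt\sigma\,U\|_{L^4}^2\lesssim D^{3/4}\Big(\int\sigma U^2\Big)^{1/4}\,.$$
Hence $\frac d{dt}\int\phi U^2\le C_1\int\sigma U^2$. By \eqref{eq:mono}, $\int\phi(c_1U^2+C_1\omega^2)$ is nonincreasing.
Its initial value is $O(\eps_L^2)$ by \eqref{eq:U0} and Lemma~\ref{lem:omk} with $R=\nu L/4$.
As $\phi\ge1$ on $\Omega_\nu$ for $t\le L$, \eqref{eq:Udecay} follows.

We turn to \eqref{eq:Ulow}. Let $\theta\le k\le1/\theta$ and $\omega=\omega_k$. Lemma~\ref{lem:omk} with $R=1$ gives $\|\omega(0)\|_{L^2(x>2)}\lesssim\eps\theta^{-2}$.
By Lemma~\ref{lem:transport} with $\bar r=1/\theta$,
$$\|\omega(t)\|_{L^2(\Omega_\nu)}\lesssim\eps\theta^{-2}\,.$$
From \eqref{eq:omk},
$$\pd_x(\zeta U)=\cH_k(\zeta\omega)-\pd_x(\zeta\omega^2)+e_k\,,\qquad e_k=\zeta_x(U+\omega^2+2\omega_x)-(\cH_k\zeta)\omega\,,$$
and $\|e_k\|_{L^2}\lesssim\eps\theta^{-3}L^{-1}$.
Consider the part of $\Sigma_{\ell,\theta}$ where $|\eta/2\xi-k|\le\delta_\ell$. There $|\xi|\gtrsim\theta/\ell$, and the symbol $i(\eta-2k\xi)+\xi^2$ of $\cH_k$ has modulus at most $3\delta_\ell|\xi|$.
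So the $L^2$ norm of $\widehat{\zeta U}$ on this part is bounded by a constant times
$$\delta_\ell\|\zeta\omega\|_{L^2}+\ell^{-1}\|\zeta\omega^2\|_{L^1}+\theta^{-1}\ell\,\|e_k\|_{L^2}\lesssim\eps\theta^{-4}\delta_\ell\,.$$
The set $\Sigma_{\ell,\theta}\cap\{\xi\eta>0\}$ is covered by $O(\theta^{-1}\delta_\ell^{-1})$ such parts. Summing the squares proves \eqref{eq:Ulow} on that set.
For $\xi\eta<0$, apply the same argument to $U(t,x,-y)$.
\end{proof}

\section{Large time behavior of the phase shift}
We now estimate $g=\log(M/N)$. Every estimate for $g$ also holds for $g^*$. By \eqref{eq:loglax},
\begin{equation}\label{eq:g}
\cH_{-1}g=U+2f^0_xg_x+g_x^2\,.
\end{equation}

\begin{lemma}\label{lem:grad}
For $0\le t\le L$,
$$\|\nabla g\|_{L^2(\Omega_\nu)}+\|g_{xx}\|_{L^2(\Omega_\nu)}+\|g_x\|_{L^4(\Omega_\nu)}^2\lesssim\eps_L\,.$$
\end{lemma}
\begin{proof}
Let $\omega=g_x$. Lemma~\ref{lem:transport}, with \eqref{eq:r}, \eqref{eq:gapriori} and \eqref{eq:g0}, gives $\|\omega\|_{L^2(\Omega_\nu)}\lesssim\eps$.
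Let $\phi(x)\ge0$ vanish outside $\Omega_{\nu/2}$ and equal $1$ on $\Omega_\nu$, with $|\pd_x^j\phi|\lesssim L^{-j}$.
Multiplying $\omega_y=\omega_{xx}+(2r\omega+\omega^2+U)_x$ by $\phi\omega$, we get
$$\int\phi\omega_x^2=\int\Big(\frac12\phi_{xx}+\phi r_x-\phi_xr\Big)\omega^2-\frac23\int\phi_x\omega^3-\int(\phi\omega)_xU\,.$$
By \eqref{eq:r} and \eqref{eq:Udecay}, it follows that $\|\omega_x\|_{L^2(\Omega_\nu)}\lesssim\eps_L$.
Then \eqref{eq:GN1} gives $\|\omega\|_{L^6(\Omega_\nu)}^6\lesssim\eps^4\eps_L^2$. A second application of Lemma~\ref{lem:transport} now yields $\|\omega\|_{L^2(\Omega_\nu)}\lesssim\eps_L$.
The $L^4$ bound follows by interpolation, and the bound on $g_y$ follows from \eqref{eq:g}.
\end{proof}

\begin{lemma}\label{lem:sup}
For $0\le t\le L$, we have $\|g+g^*\|_{L^\infty(\Omega_\nu)}\lesssim(\eps\eps_L)^{1/2}$.
\end{lemma}
\begin{proof}
Take any point of $\Omega_{2\nu}$, and let $\cQ$ be the square of side $\nu L$ centered there. Let $\zeta$ be a cutoff at scale $L$, supported in $\cQ$ and equal to $1$ on the concentric square $\cQ'$ of half the side.

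We first bound the oscillation of $g$ on $\cQ'$. Let $\bar g$ be the mean of $g$ over $\cQ$, and let $\tilde g=\zeta(g-\bar g)$.
Write $I(\Sigma)$ for the integral of $|\widehat{\tilde g}|$ over a set $\Sigma$. By Poincar\'e's inequality and Lemma~\ref{lem:grad},
$$L^{-1}\|\tilde g\|_{L^2}+\|\nabla\tilde g\|_{L^2}+\|\tilde g_{xx}\|_{L^2}\lesssim\eps_L\,.$$
The function $(\eta^2+\xi^4)^{-1}$ is integrable outside the unit disc. So the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:I1}
I(\{|(\xi,\eta)|\ge1\})+I(\{|(\xi,\eta)|\le1/L\})\lesssim\eps_L\,,\qquad I(\Sigma_\ell)\lesssim\eps_L\quad(1\le\ell\le L)\,.
\end{equation}
To sum over $\ell$ we need a second bound. By \eqref{eq:g},
$$\cH_{-1}\tilde g=\zeta U+\zeta g_x^2+e_1+e_2\,,\qquad e_1=2(\zeta f^0_x-\zeta_x)g_x\,,\quad e_2=(\cH_{-1}\zeta)(g-\bar g)\,.$$
Here $\|\zeta g_x^2\|_{L^1}\lesssim\eps$, $\|e_1\|_{L^2}\lesssim\eps L^{-1/2}$ and $\|\nabla e_2\|_{L^2}\lesssim\eps/L$.
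On $\Sigma_\ell$, the Fourier transforms of these three terms therefore have $L^2$ norms $O(\eps/\ell)$, $O(\eps L^{-1/2})$ and $O(\eps\ell/L)$. All are $O(\eps\delta_\ell)$.

Let $\Sigma'$ be the part of $\Sigma_{\ell,\theta}$ where $|\eta+2\xi|\ge\theta/\ell$. On $\Sigma'$ the symbol of $\cH_{-1}$ has modulus at least $\theta/\ell$.
So \eqref{eq:Ulow} gives $I(\Sigma')\lesssim\eps\theta^{-6}\delta_\ell^{1/2}$.
The rest of $\Sigma_\ell$ has measure $O(\theta\ell^{-2})$, and so it contributes $O(\theta^{1/2}\|\nabla\tilde g\|_{L^2})$.
Choosing $\theta=\delta_\ell^{1/13}$, we obtain $I(\Sigma_\ell)\lesssim\eps\delta_\ell^{1/26}$. With \eqref{eq:I1},
$$I(\Sigma_\ell)\lesssim(\eps\eps_L)^{1/2}\delta_\ell^{1/52}\,.$$
The sum of $\delta_\ell^{1/52}$ over dyadic $\ell\in[1,L]$ is bounded independently of $L$. Hence
\begin{equation}\label{eq:osc}
\|g-\bar g\|_{L^\infty(\cQ')}\lesssim(\eps\eps_L)^{1/2}\,.
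\end{equation}

It remains to control one average of $g+g^*$. Let $\zeta_1\ge0$ be supported in $\cQ'$, with $\int\zeta_1=1$ and $|\pd^\beta\zeta_1|\lesssim L^{-2-|\beta|}$.
By \eqref{eq:loglax} and \eqref{eq:N},
\begin{align*}
f_t&=6f_y-f_{xxx}-3f_{xy}+2f_x^3-6f_x^2-6f_xf_y-3V\,,\\
f^0_t&=6f^0_y+6f^0_{xx}+6(f^0_x)^2\,.
\end{align*}
In the starred equations $\pd_y$ and $V$ change sign. Thus $V$ cancels from $\pd_t(g+g^*)$.
By Lemma~\ref{lem:grad}, $|\int\zeta_1g_y|\lesssim\eps_L/L$. By the same lemma, \eqref{eq:f0} and \eqref{eq:apriori},
$$\|\nabla f\|_{L^2(\cQ)}+\|\nabla f^0\|_{L^2(\cQ)}\lesssim\eps L^{1/4}\,,\qquad\|f_x\|_{L^6}\lesssim\eps\,.$$
So the nonlinear terms contribute $O(\eps L^{-3/2})$. The same is true of $f_{xxx}$, $f_{xy}$ and $f^0_{xx}$ after integration by parts. Therefore
$$\Big|\frac d{dt}\int\zeta_1(g+g^*)\Big|\lesssim\frac{\eps_L}L\,.$$
By \eqref{eq:g0}, $|\int\zeta_1(g+g^*)|\lesssim\eps_L$ for $0\le t\le L$. Together with \eqref{eq:osc} for $g$ and $g^*$, this proves the lemma on $\Omega_{2\nu}$, and $\nu$ is arbitrary.
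\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose first that $u$ is regular. Recall that $\Gamma=g+g^*+\log(NN^*/a)$.

Take $\nu=1$ and $L=t+L_0$. By Lemma~\ref{lem:sup}, \eqref{eq:f0} and \eqref{eq:Lambda}, we have $|\Gamma|+|\Lambda|\lesssim\eps$ for $x>t+L_0$.
Since $\|\Lambda_x\|_{L^2_x}\lesssim\eps$, it follows that $|\Lambda|\lesssim\eps\la x-4t\ra^{1/2}$ for all $x$. So \eqref{eq:mean} gives, for $|\beta|\lesssim1$,
\begin{equation}\label{eq:xb}
|x(t,y)-4t-\beta|\lesssim\int e^{-|x-4t|}|\Lambda-2\beta|\,dx\,.
\end{equation}
The choice $\beta=0$ proves \eqref{eq:bdd}.

Now let $\nu\in(0,1]$ and $L=t\ge L_0$, and put $\vartheta(t,y)=\frac12\log(NN^*/a)(t,4t,y)$.
By Lemma~\ref{lem:sup}, \eqref{eq:f0} and \eqref{eq:Lambda},
$$|\Lambda-2\vartheta|\lesssim(\eps\eps_t)^{1/2}+\eps t^{-1/2}\la x-4t\ra\qquad\text{on $\Omega_\nu$.}$$
The region $x\le\nu t$ contributes $O(\eps e^{-t})$ to \eqref{eq:xb}. Hence
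\begin{equation}\label{eq:final1}
\sup_y|x(t,y)-4t-\vartheta(t,y)|\lesssim(\eps\eps_t)^{1/2}\,.
\end{equation}
Differentiating \eqref{eq:Lambda}, we get on $\Omega_\nu$
$$|\Lambda_x|\lesssim\int_0^\infty e^{-2s}|\Gamma_x(x+s)|\,ds\,,\qquad
|\Lambda_{xx}|\lesssim\int_0^\infty e^{-2s}(|\Gamma_{xx}|+\Gamma_x^2)(x+s)\,ds\,.$$
By Lemma~\ref{lem:grad} and \eqref{eq:f0}, $\Lambda_{xx}$ is $O(\eps_t)$ in $L^2(\Omega_\nu)$, and $\Lambda_x$ is $O(\eps_t)$ in $L^2$ of any strip $|x-4t|\le C$.
With \eqref{eq:bdd} and \eqref{eq:apriori}, this gives $\|d(t,\cdot)\|_{L^2}\lesssim\eps_t$. By \eqref{eq:slice} and \eqref{eq:Udecay},
\begin{equation}\label{eq:final2}
\|u(t)-\varphi(x-x(t,y))\|_{L^2(x>\nu t)}\lesssim\eps_t\,.
\end{equation}
At $t=0$, $\mu=\log m$ satisfies $\frac d{dy}\int\rho_0\mu\,dx=\int\rho_0(v_0+\mu_x^2)\,dx$. Since $m_x\in\cC$, the integral $\int\rho_0\mu\,dx$ goes from $0$ to $\log a$. Thus
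$$h=\frac18\int\varphi v_0+\frac18\int\varphi\mu_x^2\,,$$
and \eqref{eq:h} follows from \eqref{eq:mu}.

For general $v_0\in L^1\cap L^2$, choose $v_{0,j}\in\cD$ converging to $v_0$ in $L^2$ and satisfying \eqref{eq:approx}.
As in the proof of Theorem~\ref{thm:L2}, a subsequence of the phases converges locally uniformly to a function satisfying \eqref{eq:OS}.
The corresponding solutions of \eqref{eq:m} satisfy
$$(I-\cK v_{0,j})(m_j-m)=\cK((v_{0,j}-v_0)m)\,,$$
so $m_j\to m$ uniformly by \eqref{eq:Kinf} and Lemma~\ref{lem:m}. Hence $A_j'\to A'$ in $L^1$, $a_j\to a$, and $N_j\to N$ uniformly. The same holds for the starred quantities.
Therefore \eqref{eq:bdd}, \eqref{eq:h}, \eqref{eq:final1} and \eqref{eq:final2} pass to the limit. Since $\eps_t\to0$, we obtain \eqref{eq:AS}.

It remains to find the limit of $\vartheta$. Write $y=-4t+2\sqrt t\,s$. By \eqref{eq:N},
$$N(t,4t,y)=1+\int E_+(16t,\,8t+2\sqrt t\,s-y')A'(y')\,dy'\,.$$
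For fixed $y'$, the kernel is a distribution function of $s$, and it tends to $\Phi(s)$ as $t\to\infty$. The convergence is uniform in $s$ because $\Phi$ is continuous.
By dominated convergence and $\int A'=a-1$, we get $\frac12\log N(t,4t,y)-\Theta(s)\to0$ uniformly in $y$.
The same holds for $N^*$ with $y$ replaced by $-y$. Now \eqref{eq:profile} follows from \eqref{eq:final1}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
For (i), take $v_0=\lambda^{-\gamma}\varphi(x)e^{-y^2/\lambda^2}$ with $\max(1/p,1/2)<\gamma<1$.
As $\lambda\to\infty$, $v_0\to0$ in $W^{s,p}\cap H^s$, while $h\gtrsim\lambda^{1-\gamma}$ by \eqref{eq:h}.
For (ii), use \eqref{eq:OS} to replace $u$ by $\varphi(x-x(t,y))$. Then integrate over $|y|\le(4-\delta)t$, apply \eqref{eq:profile}, and let $\delta\to0$.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:identity}}\label{ap}
Let $w=\pd_x\log\psi$ and $p=\pd_y\log\psi$. Differentiating \eqref{eq:loglax} in $x$ and using $V_x=U_y=\pd_y(p-w_x-w^2)$ gives the modified KP-II equation
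$$w_t+w_{xxx}-6w^2w_x+6w_xp+3p_y=0\,,\qquad p_x=w_y\,.$$
The functions $r$ and $p^0=\pd_y\log\psi^0=r_x+r^2$ satisfy the same equation with $\cR$ on the right side. So $\omega=w-r$ and $\pi=p-p^0=q+\omega^2$ satisfy $\pi_x=\omega_y$ and
$$\omega_t+\omega_{xxx}-2(3r^2\omega+3r\omega^2+\omega^3)_x+6(r_x\pi+p^0\omega_x+\omega_x\pi)+3\pi_y=-\cR\,.$$
Multiply by $2\omega$ and use
\begin{align*}
2\omega\omega_{xxx}&=\{(\omega^2)_{xx}-3\omega_x^2\}_x\,,\\
-4\omega(3r^2\omega+3r\omega^2+\omega^3)_x&=-(6r^2\omega^2+8r\omega^3+3\omega^4)_x-12rr_x\omega^2-4r_x\omega^3\,,\\
12\omega\omega_x(p^0+\pi)&=6(p^0\omega^2+\pi\omega^2)_x-6r_y\omega^2-2(\omega^3)_y\,,\\
6\omega\pi_y&=6(\omega\pi)_y-3(\pi^2)_x\,.
\end{align*}
This gives
\begin{multline*}
\pd_t\omega^2+\pd_x\{(\omega^2)_{xx}-3\omega_x^2-3q^2+6r_x\omega^2-8r\omega^3\}+\pd_y\{6q\omega+4\omega^3\}\\
=6(r_y+2rr_x)\omega^2+4r_x\omega^3-12r_x\omega\pi-2\cR\omega\,.
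\end{multline*}
Substitute $r_y=r_{xx}+2rr_x$ and $\pi=U+\omega_x+2r\omega+\omega^2$. The right side becomes
$$12r_{xx}\omega^2-6(r_x\omega^2)_x-8r_x\omega^3-12r_xU\omega-2\cR\omega\,,$$
which proves \eqref{eq:virial}.\qed

\end{document}
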